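\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\I}{\mathbf I}
\newcommand{\tH}{\tilde H}

\begin{document}
\title{The optimal stability time for semilinear quantum harmonic oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small solutions of
$$i\psi_t=(-\Delta+|x|^2+M)\psi+\partial_{\bar z}G(\psi),\qquad x\in\R^d,$$
where $M$ is a generic Hermite multiplier whose eigenvalues decay like $j^{-k}$. For every $s>d/2$ we prove that data of size $\epsilon$ in the Sobolev space of order $s$ stay of size $\epsilon$ for a time $\epsilon^{-r}$, with $r$ explicit and linear in $s$. For the cubic Gross--Pitaevskii equation in any dimension $d\ge2$ we prove a matching instability result: for large $s$, the stability time is $\epsilon^{-2s/(k+3)+O(1)}$. In particular, the regularity in the theorem of Gr\'ebert, Imekraz and Paturel cannot be chosen independently of $r$.
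\end{abstract}
\maketitle

\section{Introduction, statement of the results}

This paper concerns the time during which a given Sobolev norm stays small along the flow of
\begin{equation}\label{nls}
i\psi_t=(T+M)\psi+\partial_{\bar z}G(\psi),\qquad \psi(0)=\psi_0 .
\end{equation}
Here $T=-\Delta+|x|^2$ acts on $\R^d$, and $G$ is a smooth real function, defined near $0\in\mathbb C$ and vanishing there to order at least $p\ge3$. The eigenvalues of $T$ are $\lambda_j=2j+d-2$, $j\ge1$, with spectral projectors $\Pi_j$. Given $k\ge1$, the Hermite multiplier is
$$M=\sum_{j\ge1}m_j\Pi_j,\qquad m_j=\tilde m_j\,j^{-k},$$
where the $\tilde m_j$ are independent and uniform on $[-1/2,1/2]$.\footnote{The proofs are unchanged if $j^{-k}$ is replaced by $\lambda_j^{-k}$, which is the labelling of \cite{GIP} for $d\ge2$. In the notation of that paper, $G(z)=g(z,\bar z)$.} The linear frequencies are $\omega_j=\lambda_j+m_j$. We write $\tH^s$ for the domain of $T^{s/2}$, with norm $\|u\|_s=\|T^{s/2}u\|_{L^2}$. Solutions are understood in $C^0\tH^s\cap C^1\tH^{s-2}$.

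Gr\'ebert, Imekraz and Paturel \cite[Theorem 1.1]{GIP} proved the following for almost every $m$. For each $r$ there is $s_0(r)$ such that, if $s\ge s_0(r)$ and $\|\psi_0\|_s\le\epsilon\ll1$, then $\|\psi(t)\|_s\le2\epsilon$ for $|t|\le c\epsilon^{-r}$. The index $s_0(r)$ produced by their iteration grows at least exponentially with $r$. Our first result makes it linear, and applies to every $s>d/2$.

\begin{theorem}\label{A}
Let $d,k\ge1$. For almost every $m$ the following holds for every $G$ as above. If $d$ is odd or $G$ is even, set $\kappa=k+3$, and replace $p$ by $p+1$ if $p$ is odd. Otherwise set $\kappa=2k+4$. Let
$$s>\frac d2,\qquad r<(p-2)\Big(1+\frac{s-d/2}{\kappa}\Big).$$
If $\epsilon$ is small enough and $\|\psi_0\|_s\le\epsilon$, then the solution of \eqref{nls} exists and satisfies $\|\psi(t)\|_s\le2\epsilon$ for $|t|\le\epsilon^{-r}$.
\end{theorem}

The choice $G(z)=\frac12|z|^4$ gives the Gross--Pitaevskii equation
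\begin{equation}\label{GP}
i\psi_t=(T+M)\psi+|\psi|^2\psi ,
\end{equation}
for which the exponent in Theorem \ref{A} has slope $2/(k+3)$ in $s$. Our second result shows that this slope is exact.

\begin{theorem}\label{B}
Let $d\ge2$ and $k\ge1$. There are $s_1$ and $C_0$, depending only on $d$ and $k$, with the following property. For almost every $m$, every $s\ge s_1$ and every small enough $\epsilon$, equation \eqref{GP} has a solution such that
$$\|\psi(0)\|_s\le\epsilon,\qquad \|\psi(t)\|_s\ge(5/4)^s\epsilon\quad\text{for some }0<t\le\epsilon^{-\frac{2s}{k+3}-C_0}.$$
\end{theorem}

Let $t_s(\epsilon)$ be the largest time up to which all solutions of \eqref{GP} with $\|\psi_0\|_s\le\epsilon$ satisfy $\|\psi(t)\|_s\le2\epsilon$. For $d\ge2$, almost every $m$, large $s$ and small $\epsilon$, the two theorems give
$$\epsilon^{-\frac{2s}{k+3}+C}\le t_s(\epsilon)\le\epsilon^{-\frac{2s}{k+3}-C},\qquad C=C(d,k).$$
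Thus the best possible index in the theorem of \cite{GIP} is
$$s_0(r)=\frac{k+3}2\,r+O(1)$$
in every odd dimension $d\ge3$. The same holds in even dimensions within the class of even nonlinearities. We prove no instability for $d=1$, and we do not claim that the slope in Theorem \ref{A} is optimal when $\kappa=2k+4$ or $p>4$. Theorem \ref{B} limits the time of stability, not the lifespan.

\medskip

Birkhoff normal forms for PDEs go back to Bourgain, Bambusi and Gr\'ebert; see \cite{Bo00,BG06}. On the circle, Biasco, Massetti and Procesi \cite{BMP} obtained stability exponents linear in $s$; see also \cite{LX}. Some results use a Sobolev index independent of $r$. They control only the low actions (\cite{BeG1}, and \cite{AK} for the harmonic oscillator), or assume more regularity than they control \cite{BBGI,SLD}, or use specially designed potentials \cite{BeG2}. Theorem \ref{B} shows that for \eqref{GP} some restriction of this kind is unavoidable.

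On two-dimensional tori, the growth mechanism of \cite{CKSTT} has been adapted to equations with a potential \cite{Gu,Giu,BGL}. In \cite{Gu} the modes are taken so high that the potential barely detunes the resonances. This is not possible here when $s\gg k$, because the detuning caused by $M$ far exceeds the interaction between high modes. We know of no earlier matching bounds for the slope in a non-resonant problem of this type.

\medskip

Here is the origin of the exponent for \eqref{GP}. The nonlinearity moves frequencies by $O(\epsilon^2)$, so only divisors below $\epsilon^2$ matter. There are about $J^3$ quartets of size $J$ with $j_1+j_4=j_2+j_3$. Their divisors spread over a length $J^{-k}$, so the smallest is about $J^{-k-3}$. Resonances therefore start at $J=\epsilon^{-2/(k+3)}$, and modes of that size need a time about $J^s$ to exchange energy.

For Theorem \ref{A} we remove exactly the terms whose divisor exceeds a threshold depending on $\epsilon$. The homological equation is solved by averaging along the linear flow against an integrable kernel, so no estimate on products of eigenfunctions is needed. This device is used with a fixed threshold by Sun, Li and Dong \cite[Section 3]{SLD}, and is related to the filters of \cite{HW}. We then use Sobolev weights that are constant on clusters of resonant modes, an idea taken from \cite{Bo99,BFM,BeG2}. A first moment bound on the clusters gives the sharp exponent.

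For Theorem \ref{B} we use the amplitude of the ground mode as a parameter, as in \cite{Bo00}, but in order to create a resonance. Its direct effect on the quartet is only $\epsilon^2J^{-1/2}$, which is too weak. However, it splits a degenerate low eigenvalue by an amount of order $\epsilon^2$. The beating of the two split modes cancels the divisor of the quartet, through a resonant term of degree eight.

Section \ref{s2} contains the normal form theorem. Theorem \ref{A} is proved in Subsection \ref{s31} and Theorem \ref{B} in Subsection \ref{s32}.

\section{The Birkhoff normal form}\label{s2}

\subsection{The abstract model}
Fix $s\ge\sigma>d/2$. Let $\E$ be a closed subspace of $L^2(\R^d)$ with an orthonormal basis of eigenfunctions of $T$. Let $L$ be a self-adjoint operator on $\E$, diagonal in this basis. Then $e^{itL}$ preserves all our Sobolev norms. On the phase space $\E\cap\tH^s$ we use the real product $(u,v)=2\operatorname{Re}\int u\bar v$, the corresponding gradient $\nabla$, and the notation
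$$X_P=-i\nabla P,\qquad \{F,P\}=dF(X_P),\qquad H_L(u)=\int \bar u\,Lu .$$
Equation \eqref{nls} has Hamiltonian $H_0+\int G(u)$, where $H_0=H_{T+M}$.

A monomial in the coordinates of $u$ and $\bar u$ has \emph{frequency} $\Omega$ if $u\mapsto e^{itL}u$ multiplies it by $e^{it\Omega}$. The operator $\{H_L,\cdot\}$ then multiplies it by $i\Omega$. Identities between polynomials are checked on finite sums of basis vectors, and extend by density.

\subsection{Polynomial structure}

\begin{definition}
A real homogeneous polynomial $P$ of degree $q$ is \emph{tame} if $\nabla P(u)=\mathcal A(u,\dots,u)$, where $\mathcal A$ is symmetric, $\R$-multilinear, and
\begin{equation}\label{tame}
\|\mathcal A(u_1,\dots,u_{q-1})\|_{s'}\le C\sum_i\|u_i\|_{s'}\prod_{l\ne i}\|u_l\|_\sigma\qquad\text{for }s'\in\{\sigma,s\}.
\end{equation}
The best constant $C$ is denoted by $|P|$.
\end{definition}

The vector field of $\{P,P'\}$ is the commutator of those of $P$ and $P'$. Substituting one estimate \eqref{tame} into the other gives
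\begin{equation}\label{bracket}
|\{P,P'\}|\le C_{q,q'}|P|\,|P'| .
\end{equation}

Recall that $\|u\|_s\asymp\|u\|_{H^s}+\||x|^su\|_{L^2}$ \cite{DG}. The usual product and composition estimates in $H^s$ thus show that the Taylor polynomials of $\int G(u)$ are tame, and that $u\mapsto\partial_{\bar z}G(u)$ is smooth near $0$ in $\tH^s$. In particular, a solution of \eqref{nls} continues as long as it is small in $\tH^s$.

\subsection{The normal form theorem with a threshold}
Fix a real even function $\theta\in C_c^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$. The next lemma is the tame version of \cite[Lemma 3.1]{SLD}.

\begin{lemma}\label{homo}
Let $P$ be tame. Define $Z$ and $\chi$ by multiplying each monomial of $P$ by $\theta(\Omega)$ and by $i(1-\theta(\Omega))/\Omega$ respectively. Then $Z$ and $\chi$ are real and tame, and
$$P+\{H_L,\chi\}=Z,\qquad |Z|+|\chi|\le C|P|,$$
where $C$ depends only on $\theta$.
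\end{lemma}

\begin{proof}
Both multipliers belong to $H^1(\R)$, and $\Omega\mapsto-\Omega$ changes each into its conjugate. So each has the form $\int\varphi(t)e^{it\Omega}dt$ with $\varphi\in L^1(\R)$ real. The corresponding polynomial is $\int\varphi(t)\,P\circ e^{itL}\,dt$, and $|P\circ e^{itL}|=|P|$. The identity holds monomial by monomial.
\end{proof}

\begin{theorem}\label{NF}
Let $3\le p\le N$ and $H=H_L+\sum_{q=p}^NP_q+R$, with $P_q$ of degree $q$ and $|P_q|\le C_*$. Assume that for $\|u\|_s\le1/C_*$ the field $X_R$ is $C^1$ and $\|X_R(u)\|_s\le C_*\|u\|_s^N$. Let $0<\eta\le1$ and $\varrho=\eta^{1/(p-2)}$. There is a canonical transformation $\tau$, defined together with its inverse for $\|u\|_s\le c\varrho$, such that
$$H\circ\tau=H_L+\sum_{q=p}^NZ_q+R'$$
and:
\begin{itemize}
\item[(a)] $|Z_q|\le C\eta\varrho^{2-q}$, and the monomials of $Z_q$ satisfy $|\Omega|\le\eta$;
\item[(b)] $\|X_{R'}(u)\|_s\le C(\|u\|_s/\varrho)^N$;
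\item[(c)] $\tau$ is a product of time-one flows of homogeneous polynomials $\chi_q$ with $|\chi_q|\le C\varrho^{2-q}$, and $\|D\tau^{\pm1}(u)-\mathrm{Id}\|_{\tH^s\to\tH^s}\le C\|u\|_s^{p-2}/\eta$.
\end{itemize}
The constants $c,C$ do not depend on $\eta$, $L$ or $\E$.
\end{theorem}

\begin{proof}
Rescale $u$ by $\varrho$ and time by $1/\eta$. This replaces $L$ by $L/\eta$ and $P_q$ by $\varrho^{q-p}P_q$, and preserves the hypothesis on $R$. We may therefore assume $\eta=1$.

For $q=p,\dots,N$ in turn, apply Lemma \ref{homo} to the current term of degree $q$. Let $\phi^t$ be the flow of the resulting $\chi_q$. For $|t|\le1$ it is defined on a fixed ball, and $D\phi^t=\mathrm{Id}+O(\|u\|_s^{q-2})$. The new Hamiltonian is
$$H_L+\int_0^1\{H_L,\chi_q\}\circ\phi^t\,dt+(H-H_L)\circ\phi^1 .$$
The unboundedness of $L$ is harmless here. By the homological equation, the vector field of $\chi_q\circ e^{-itL}$ is $C^1$ in $t$ with values in $\tH^s$. On the unknown $e^{itL}u$ we are thus making an ordinary time-dependent change of variables (see also \cite[Lemma 3.2]{SLD}).

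Expand the compositions by Taylor's formula in $t$. Terms of degree below $q$ are unchanged, and the term of degree $q$ becomes $Z_q$. The other terms of degree at most $N$ are bounded by \eqref{bracket}. What remains has a vector field of size $O(\|u\|_s^N)$, because $X_{F\circ\phi}=(D\phi)^{-1}X_F\circ\phi$. None of these bounds involves $L$ or $\E$.
\end{proof}

\begin{remark}\label{sym}
A unitary map that commutes with $T$ and $L$ and preserves every $P_q$ also preserves every $\chi_q$ and $Z_q$. For instance, if only even degrees occur among the $P_q$, the same is true of the $Z_q$.
\end{remark}

\section{Dynamical consequences}

\subsection{Stability in any dimension}\label{s31}
Take $\E=L^2$ and $L=T+M$. The \emph{type} of a monomial of degree $q$ consists of the levels $j_1\ge\dots\ge j_q$ of its factors and of signs $\varsigma_i$, equal to $1$ for $u$ and $-1$ for $\bar u$. Its frequency is $\Omega=\sum\varsigma_i\omega_{j_i}$.

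\begin{lemma}\label{low}
For almost every $m$ and every $N$ there is $\eta_0\in(0,1]$ such that every type with $q\le N$ and $|\Omega|\le\eta_0$ satisfies
$$\sum_i\varsigma_i\lambda_{j_i}=\sum_{j_i=1}\varsigma_i=\sum_{j_i=3}\varsigma_i=0 .$$
\end{lemma}

\begin{proof}
Since $m_j\to0$, the sums of at most $N$ terms $\pm m_j$ with $j\ne1,3$ form a compact set. The numbers $l_0+l_1m_1+l_3m_3$, with $l\in\mathbb Z^3\setminus\{0\}$ and $|l_1|,|l_3|\le N$, form a closed set. Almost surely $1,m_1,m_2,\dots$ are rationally independent. The two sets are then disjoint, hence at positive distance.
\end{proof}

Two factors \emph{cancel} if they have the same level and opposite signs. A type is \emph{resonant} if $|\Omega|\le\eta$ and its factors do not all cancel in pairs. In the next two statements we consider degrees $3\le q\le N$, and only even degrees if $\kappa=k+3$.

\begin{proposition}\label{clusters}
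Fix $N$ and $\iota\in(0,1)$, and set $Q=\eta^{-2(1-\iota)/\kappa}$. For almost every $m$ and every small enough dyadic $\eta$, there is a map $j\mapsto j'$ with $j'\le j\le(1+C\eta^{\iota/2})j'$ such that every resonant type satisfies:
\begin{itemize}
\item[(i)] $j_2\,j_4\cdots j_q>Q$;
\item[(ii)] if $j_3j_4\cdots j_q\le Q$, then $\varsigma_1=-\varsigma_2$ and $j_1'=j_2'$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\omega_j\ge1/2$ and $\omega_{j+1}-\omega_j\ge1$. So a resonant type keeps at least three factors after cancellation, and at least four if $\kappa=k+3$. The smallest remaining level is therefore at most $j_*$, where $j_*=j_4$ if $\kappa=k+3$ and $j_*=j_3$ otherwise. Integrating first in the multiplier of that level, we see that a given type is resonant with probability $O(\eta j_*^k)$.

We use three elementary facts. First, resonance implies $|\sum\varsigma_i\lambda_{j_i}|\le N$, which leaves $O(1)$ choices for $j_1$ once the other levels are fixed. Second, there are $O(Q\log^NQ)$ tuples $(x,j_4,\dots,j_q)$ of positive integers with product at most $Q$. Third, for such a tuple,
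\begin{equation}\label{count}
x\ge j_3\quad\Longrightarrow\quad xj_*^k\le Q^{\kappa/2-1}.
\end{equation}
Indeed $xj_4^k\le(xj_4)^{(k+1)/2}$ because $k\ge1$, and $xj_3^k\le x^{k+1}$.

Since $\eta Q^{\kappa/2}=\eta^\iota$, each of the following quantities is $O(\eta^\iota|\log\eta|^{N+1})$.
\begin{enumerate}
\item The probability that (i) fails. Take $x=j_2$ in \eqref{count}, and note that $j_3$ has at most $x$ values.
\item The probability that some resonant type has $j_3\cdots j_q\le Q$ and $j_2>1/\eta$. In that case $\sum_{i\ge3}\varsigma_im_{j_i}$ is within $O(\eta)$ of an integer. This shorter sum keeps at least one term after cancellation, and at least two if $\kappa=k+3$. For given $j_3,\dots,j_q$ the probability is thus $O(\eta j_*^k)$, and we take $x=j_3$.
\item The expectation of $\Sigma=\sum j_3/j_2$, summed over the resonant types with $j_3\cdots j_q\le Q$ and $j_2\le1/\eta$. Take $x=j_3$; the sum over $j_2$ costs a logarithm.
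\end{enumerate}
By the Markov inequality and the Borel--Cantelli lemma, for small dyadic $\eta$ the first two events do not occur and $\Sigma\le\eta^{\iota/2}$.

Each type counted in $\Sigma$ then has $j_3\le\eta^{\iota/2}j_2$. This forces $\varsigma_1=-\varsigma_2$ and $j_1-j_2\le Cj_3$. Hence $\sum\log(j_1/j_2)\le C\eta^{\iota/2}$. Consider the union of the corresponding intervals $[j_2,j_1]$. Let $j'$ be the left end of the component containing $j$, and $j'=j$ if there is none.
\end{proof}

Put $w_j=\lambda_{j'}^s$, $w=\sum w_j\Pi_j$ and $\mathcal N(u)=\int\bar u\,wu$. Then $\mathcal N(u)=(1+o(1))\|u\|_s^2$ as $\eta\to0$, uniformly in $u$.

\begin{lemma}\label{energy}
Let $s>\sigma$. Let $Z$ be tame of degree $q$, with all its frequencies in $[-\eta,\eta]$. Then
$$|\{\mathcal N,Z\}(u)|\le C|Z|\,\|u\|_s^q\,Q^{-(s-\sigma)/2}\log^NQ .$$
\end{lemma}

\begin{proof}
Let $[j]$ be the least power of $2$ that is at least $j$, and $u_\ell=\sum_{[j]=\ell}\Pi_ju$. We have
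$$\{\mathcal N,Z\}(u)=\sum_{\ell_1,\dots,\ell_{q-1}}\big(iwu,\mathcal A(u_{\ell_1},\dots,u_{\ell_{q-1}})\big).$$
Consider first the terms with $\prod\ell_i/\max\ell_i\le Q$. Their sum is obtained by multiplying each monomial of $Z$ by
$$i\sum_{a:\,Q_a\le Q}\varsigma_aw_{j_a},\qquad Q_a=\prod_{b\ne a}[j_b]\Big/\max_{b\ne a}[j_b].$$
This factor vanishes if all factors cancel in pairs, since $Q_a=Q_b$ when $j_a=j_b$. For a resonant type, (i) gives $Q_a>Q$ for $a\ge3$. Moreover $Q_1=Q_2\ge j_3\cdots j_q$, so the factor vanishes by (ii).

For the other terms, fix the first position at which $\max\ell_i$ is attained, and relabel it $1$. Fix $\ell_2,\dots,\ell_{q-1}$, whose product exceeds $Q$, and sum over $\ell_1$ inside $\mathcal A$. The first argument becomes a projection of $u$ on levels with $[j]\ge\max_{i\ge2}\ell_i$. Each term on the right of \eqref{tame}, with $s'=s$, is then at most
$$C|Z|\,\|u\|_s^{q-1}(\ell_2\cdots\ell_{q-1})^{-(s-\sigma)/2}.$$
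We conclude by using $\|wu\|_{-s}\le\|u\|_s$ and summing over the dyadic $\ell_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $m$ satisfy Lemma \ref{low}, and Proposition \ref{clusters} for both values of $\kappa$, all $N$ and all rational $\iota$. Choose $\sigma\in(d/2,s)$, then $\iota$, then $N\ge p$, so that
$$r'=(p-2)\Big(1+(1-\iota)^2\frac{s-\sigma}\kappa\Big)>r,\qquad \iota N>r+1 .$$
If $d$ is odd, first apply Theorem \ref{NF} with the fixed threshold $\eta_0$. All $\lambda_j$ are odd, so by Lemma \ref{low} this removes the odd degrees up to $N$. Thus, whenever $\kappa=k+3$, we may assume that only even degrees $q\ge p$ occur.

Now apply Theorem \ref{NF} with a dyadic $\eta\asymp\epsilon^{(p-2)(1-\iota)}$, so that $\varrho\asymp\epsilon^{1-\iota}$. On the ball of radius $4\epsilon$, the changes of variables multiply norms by $1+o(1)$. Also $|Z_q|\epsilon^q\le C\epsilon^p$. As long as the transformed solution satisfies $\|u\|_s\le3\epsilon$, Remark \ref{sym} and Lemma \ref{energy} give
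$$\Big|\frac d{dt}\mathcal N(u)\Big|\le C\epsilon^{2+r'}|\log\epsilon|^N+C\epsilon^{1+\iota N}=o(\epsilon^{2+r}).$$
By continuity, $\|\psi(t)\|_s\le(1+o(1))\epsilon$ for $|t|\le\epsilon^{-r}$.
\end{proof}

\subsection{Instability for the multidimensional oscillator}\label{s32}

\subsubsection{Model}
Let $d\ge2$ and $G=\frac12|z|^4$. Let $\E$ be the space of functions that are even in $x_1$ and radial in $(x_2,\dots,x_d)$. It is invariant under the flow, and has the real orthonormal basis
$$\Phi_{n,l}=\text{const}\cdot L_{n-l}^{(2l+d/2-1)}(|x|^2)\,Y_{2l}(x)\,e^{-|x|^2/2},\qquad 0\le l\le n .$$
Here $L_n^{(a)}$ is the Laguerre polynomial and $Y_{2l}$ is the zonal harmonic polynomial of degree $2l$. On $E_n=\operatorname{span}_l\Phi_{n,l}$ we have $T=4n+d$ and $M=\mu_n:=m_{2n+1}$. The radial functions are $\Phi_n=\Phi_{n,0}$, normalized by $\Phi_n(0)>0$.

Let $h$ be the largest power of $2$ below $c_s\epsilon^2$, where $c_s>0$ is a small constant chosen later. Set
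$$\sigma=\frac d2+1,\quad A=2d+15,\quad \Lambda=h^{-7A/\lfloor s\rfloor},\quad J^{k+3}=h^{-1}\Lambda^{k+2}.$$
We take $s$ so large that $\Lambda^{10(d+k)}\le J$. In particular $h\le J^{-3}$. All asymptotic notation refers to $h\to0$. Implicit constants may depend on $s$ and $m$ unless they are called absolute.

A quartet $S=\{n_1,n_2,n_3,n_4\}$ is \emph{admissible} if
$$n_2\in[J,1.1J],\quad n_3\in[1.2J,1.3J],\quad n_4\in[J/\Lambda,2J/\Lambda],\quad n_1+n_4=n_2+n_3 .$$
The last relation is the only coincidence among the ten sums $n_i+n_{i'}$, $i\le i'$.

\begin{lemma}\label{quartet}
For almost every $m$, every $s$ as above and every small enough $h$, some admissible quartet satisfies:
\begin{itemize}
\item[(i)] $\Omega_*:=\mu_{n_1}-\mu_{n_2}-\mu_{n_3}+\mu_{n_4}\in[-2h,-h]$;
\item[(ii)] $|\mu_a+\mu_b-\mu_{a'}-\mu_{b'}|>Jh$ whenever $a+b=a'+b'$, $a,b\in S$ and $b'\notin S$.
\end{itemize}
\end{lemma}

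\begin{proof}
Let $X$ count the admissible quartets satisfying (i). The variable $\mu_{n_4}$ is uniform on a centered interval of length $\asymp(\Lambda/J)^k\gg J^{-k}+h$. Conditionally on $(\mu_n)_{n\ge J}$, the event (i) therefore has a constant probability $\asymp h(J/\Lambda)^k$. Hence $\mathbb EX\asymp hJ^{k+3}\Lambda^{-k-1}=\Lambda$, and events with different $n_4$ are independent.

There are $O(J^5/\Lambda)$ pairs of distinct quartets with the same $n_4$. In such a pair, one quartet has an index missing from the other. So both satisfy (i) with probability $O(h(J/\Lambda)^k\cdot hJ^k)$. It follows that $\operatorname{Var}X\lesssim\Lambda+\Lambda^{k+3}/J$, and $\mathbb P(X=0)\lesssim1/\Lambda$.

Condition (ii) consists of $O(J)$ inequalities. Given $(\mu_n)_{n\in S}$, each fails with probability $O(Jh\cdot J^k)$. The expected number of quartets satisfying (i) but not (ii) is thus $O(\Lambda J^{k+2}h)=O(1/\Lambda)$. Since $1/\Lambda$ is summable over dyadic $h$, the Borel--Cantelli lemma applies for each value of $\lfloor s\rfloor$.
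\end{proof}

We also need some integrals of eigenfunctions. The proof is postponed to the end of the paper.

\begin{lemma}\label{int}
\begin{itemize}
\item[(i)] The numbers $c_{n,l}=\int\Phi_0^2\Phi_{n,l}^2$ satisfy $c_{n,0}\asymp n^{-1/2}$ for $n\ge1$, and $c_{n,l+1}=\frac{n-l}{n+l+d/2}\,c_{n,l}$.
\item[(ii)] For large $n$ and $l\in\{0,1\}$ we have $\|\Phi_{n,l}\|_{L^4}^4\lesssim n^{d/2-2}\log n$,
$$\int|\Phi_{1,0}\Phi_{1,1}\Phi_n\Phi_{n,1}|\lesssim n^{-1/2},\qquad \Delta_n:=\int(\Phi_{1,0}^2-\Phi_{1,1}^2)\Phi_n^2\asymp n^{-1/2}.$$
\item[(iii)] For admissible quartets, $\Gamma:=\int\Phi_{n_1}\Phi_{n_2}\Phi_{n_3}\Phi_{n_4}\gtrsim J^{d/2-2}\Lambda^{-d}$.
\end{itemize}
\end{lemma}

Fix a quartet as in Lemma \ref{quartet}, and set $\delta=\frac\epsilon4(4n_3+d)^{-s/2}$. Then
\begin{equation}\label{time}
\delta^{-2}\asymp h^{-1}J^s\le h^{-\frac s{k+3}-1-14A}.
\end{equation}
It suffices to produce the growth before time $\delta^{-2}$. Fix $N\ge8$, depending on $s$, such that $J^{-N/2}\le\delta^{11}$.

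We write $x\preceq x'$ if $|x|\le h^{-C}x'$ for small $h$, with $C$ \emph{independent of $s$ and $N$}. Since $\delta\le h^{s/(2k+6)}$, the relation $x\preceq\delta^{1/2}$ implies $x=o(1)$ when $s$ is large. We use this finitely many times, and choose $s_1$ accordingly.

\subsubsection{Reduction to one resonance}
Decompose $u\in\E$ as
$$u=\xi\Phi_0+\alpha\Phi_{1,0}+\beta\Phi_{1,1}+z+y,\qquad z=\sum_{i=1}^4z_i,\quad z_i\in E_{n_i},$$
where $y$ lies in the remaining levels. Put $v=(\alpha,\beta,z)$. The \emph{order} of a monomial is its degree in $(z,y)$. We apply Theorem \ref{NF} three times, with $p=4$.

\emph{First normal form.} Work on $L^2$ with the threshold $\eta_0$ of Lemma \ref{low}. We obtain $\tau_1$ and $Z=\sum Z_q$ with $|Z_q|\lesssim1$. The monomials of $Z_4$ with $|\Omega|\le\eta_0/2$ are those of $\frac12\int|u|^4$. By Remark \ref{sym} and Lemma \ref{low}, $Z$ is $O(d)$-invariant and commutes with
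\begin{equation}\label{charges}
\|u\|_0^2,\qquad\|u\|_1^2,\qquad\|\Pi_1u\|_0^2,\qquad\|\Pi_3u\|_0^2 .
\end{equation}
We now restrict to $\E$, which $\tau_1$ preserves. Rotation invariance gives a selection rule:
\begin{itemize}
\item[(S)] a coefficient vanishes if exactly one factor is non-radial, or if exactly two are non-radial and their indices $l$ differ.
\end{itemize}
By \eqref{charges}, each monomial has as many factors $z,y$ as factors $\bar z,\bar y$. In order two, these factors lie in the same $E_n$. Monomials of order at most two have frequency $0$. Those of order four without $y$ have frequency $0$ or $\pm\Omega_*$.

\emph{Second normal form.} Apply the theorem again on $\E$, with $\eta=Jh$. We obtain $\tau_2$ and a Hamiltonian $H_0+Z'+R'$, with $|Z'_q|\lesssim h^{2-q/2}$. For $\|u\|_s=O(\epsilon)$ we have $\|X_{R'}(u)\|_s\le\delta^{10}$, and $\tau_1\tau_2$ multiplies norms by $1+o(1)$. By Lemma \ref{quartet}(ii), $Z'$ has no monomial of order four of the form $zz\bar z\bar y$ or $zz\bar y\bar y$, nor their conjugates.

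Among the polynomials commuting with \eqref{charges}, let $\mathcal I$ consist of those whose monomials have order at least six, or have order four and involve $y$. This is an ideal for the Poisson bracket. Indeed, a bracket with a monomial of order at most two either preserves the levels of the factors $z,y$ or raises the order. The bracket of two monomials of order at least four has order at least six. Monomials outside $\mathcal I$ have $|\Omega|\le2h\le\eta/2$, so all the generators of $\tau_2$ lie in $\mathcal I$. Hence $Z'-Z\in\mathcal I$.

The polynomial $Z$ depends on $\xi$ only through $|\xi|^2$. For a parameter $I_0\asymp h$, define $K(v)$ from $H_0+Z$ by setting $y=0$ and $|\xi|^2=I_0$, and by deleting the constant term and the monomials of order at least six.

\begin{proposition}\label{red}
Let $u$ solve the equation of $H_0+Z'+R'$ on $[0,\delta^{-2}]$, with $\|u\|_s=O(\epsilon)$. Assume $\xi(0)=\sqrt{I_0}$, $y(0)=0$ and $\|z(0)\|_0\preceq\delta$. Then $|\alpha|^2+|\beta|^2$ varies by $O(\delta^8)$, and
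$$\|z\|_\sigma\preceq\delta,\qquad\|\dot v-X_K(v)\|_\sigma\preceq\delta^5 .$$
\end{proposition}

\begin{proof}
The quantities $|\xi|^2$, $|\alpha|^2+|\beta|^2$ and $\|z\|_0^2+\|y\|_0^2$ commute with $H_0+Z'$, so they vary by $O(\delta^8)$. In particular $\|z\|_\sigma\preceq\delta$.

As long as $\|y\|_0\le\delta^{5/2}$, interpolation and $\delta^{-1/s}\le h^{-1}$ give
$$\|y\|_\sigma\le\|y\|_0^{1-\sigma/s}\|y\|_s^{\sigma/s}\preceq\delta^{5/2}.$$
Recall that $|Z'_q|\lesssim h^{2-q/2}$ and that each component of $u$ is $O(h^{1/2})$ in $\tH^\sigma$. When at most six arguments are estimated separately in \eqref{tame}, the loss is therefore a power of $h$ independent of $q$.

The monomials of $Z'$ that do not commute with $\|y\|_0^2$ involve $y$. They have order at least six, or order four with three factors $y,\bar y$. Hence
$$\frac d{dt}\|y\|_0^2\preceq\delta^5\|y\|_\sigma+\delta\|y\|_\sigma^3+\delta^{10}\preceq\delta^{15/2}.$$
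Thus $\|y\|_0^2\preceq\delta^{11/2}$, and the bound on $y$ persists. Finally, a monomial of $Z'$ not accounted for in $K$ has order at least six or at least two factors $y,\bar y$. These terms contribute $\preceq\delta^5$ to $\dot v$, as does the variation of $|\xi|^2$.
\end{proof}

\emph{Third normal form.} Write $K=K_2+K_4+\cdots$ according to the degree in $v$. We have $|K_q|\lesssim1$ for $q\ge4$, and $K_4=Z_4(v)+O(h)$ in the tame norm. By (S), $K_2$ is diagonal in the basis $\Phi_{n,l}$, with eigenvalues
\begin{equation}\label{eig}
4n+d+\mu_n+2I_0c_{n,l}+O(h^2).
\end{equation}
Set $\nu=2I_0(c_{1,0}-c_{1,1})>0$, and restrict $I_0$ to the interval
\begin{equation}\label{window}
|2\nu+\Omega_*|\le hJ^{-1/4}.
\end{equation}
Then $I_0\asymp h$, with constants depending only on $d$. We fix $c_s$ so that $d^sI_0\le\epsilon^2/4$.

The \emph{charge} of a monomial lists, for each of $\alpha,\beta,z_1,\dots,z_4$, the number of factors minus the number of conjugate factors. In $K$, and in all brackets formed from it, charges have the form $(x,-x,x',-x',-x',x')$. By \eqref{eig} and Lemma \ref{int}(i), in degree at most $N$ the frequency of such a monomial with respect to $K_2$ is
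\begin{equation}\label{freq}
x\nu+x'\Omega_*+O(hn_4^{-1/2})=(x-2x')\nu+o(h).
\end{equation}
Apply Theorem \ref{NF} to $K$, with $H_L=K_2$, with $\eta=h/4$, and with $\sigma$ in place of $s$. By \eqref{freq}, the cutoff $\theta(\Omega/\eta)$ acts as the projection on charges that are multiples of
$$\mathbf r=(2,-2,1,-1,-1,1).$$
Let $\tau_3$ be the transformation, and $\K$ the part of order at most four of the normal form, including $K_2$. It depends continuously on $I_0$.

The map $\tau_3$ preserves $|\alpha|^2+|\beta|^2$ and $\|z\|_0$. Monomials of order at most two commute with each $\|z_i\|_0^2$. So if $\|v\|_\sigma=O(h^{A/2})$ and $\|z\|_0\preceq\delta$, then
\begin{equation}\label{tau3}
\tau_3\text{ changes each }\|z_i\|_0^2\text{ by }\preceq\delta^4 .
\end{equation}
In the same region, the terms omitted from $\K$ have a vector field $\preceq\delta^5$.

\begin{lemma}\label{coupling}
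Set $z_i=\zeta_i\Phi_{n_i}$. The coefficient $\gamma_0$ of $\alpha^2\bar\beta^2\zeta_1\bar\zeta_2\bar\zeta_3\zeta_4$ in $\K$ satisfies $|\gamma_0|\ge2$.
\end{lemma}

\begin{proof}
Let $K_4^r$ be the part of $K_4$ with charges in $\mathbb Z\mathbf r$, and $K_4^n=K_4-K_4^r$. Then $\{K_2,\chi_4\}=-K_4^n$. The terms of degree eight in the normal form are the projection of
\begin{equation}\label{eight}
K_8+\{K_6,\chi_4\}+\big\{\{\tfrac12K_4^r+\tfrac13K_4^n,\chi_4\},\chi_4\big\},
\end{equation}
because the projection of $\{K_4^r,\chi_6\}$ is zero.

By \eqref{tame}, a coefficient of a polynomial $P$ whose factors $z$ are $z_1\bar z_2\bar z_3z_4$ is $O(|P|J^\sigma)$: put one of these factors in $\tH^{-\sigma}$ and the others in $\tH^\sigma$. Since
\begin{equation}\label{small}
hJ^\sigma\le\Lambda^{k+2}J^{d/2-3},
\end{equation}
the first two terms of \eqref{eight} contribute $O(h^{-2}\Lambda^{k+2}J^{d/2-3})$ to $\gamma_0$.

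In the double bracket, three quartic monomials are joined in a chain by two contractions. One of them must have the form $z_1\bar z_2\bar z_3z_4$. The other two must supply the four factors of $\alpha^2\bar\beta^2$ and be connected to it. Their orders are therefore $(2,2)$ or $(0,2)$. All divisors are $\asymp h$.

\emph{Orders $(2,2)$.} Both monomials have the form $\alpha\bar\beta z_i\bar z_i$, and each has a radial factor $z_i$ or $\bar z_i$. At an end of the chain, this is the uncontracted one. In the middle, it is the one contracted with $z_1\bar z_2\bar z_3z_4$, by (S). By (S) again, the other factor has $l=1$. There are thus boundedly many terms. By Lemma \ref{int}(ii), H\"older's inequality and \eqref{small}, their sum is
$$O\big(h^{-2}n_4^{-1}\cdot\Lambda J^{d/2-2}\log J\big)=O(h^{-2}\Lambda^2J^{d/2-3}\log J).$$

\emph{Orders $(0,2)$.} The monomial of order two is in the middle. By (S), all factors $z$ are radial, and the middle monomial belongs to
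$$\sum_i(P_i|\alpha|^2+P_i'|\beta|^2)|\zeta_i|^2,\qquad P_i-P_i'=2\Delta_{n_i}+O(h).$$
This is a part of $K_4^r$. The two ends are $c'\alpha^2\bar\beta^2$ and $c''\zeta_1\bar\zeta_2\bar\zeta_3\zeta_4$, where
$$c'=\frac12\int\Phi_{1,0}^2\Phi_{1,1}^2+O(h),\qquad c''=2\Gamma+O(hJ^\sigma).$$
They enter through $\chi_4$ and commute with each other, so the two ways of ordering them give the same result. If $\Omega',\Omega''$ are their frequencies, the total has modulus
$$\Big|\frac{2c'c''}{\Omega'\Omega''}\big(\Delta_{n_1}-\Delta_{n_2}-\Delta_{n_3}+\Delta_{n_4}+O(h)\big)\Big|\gtrsim h^{-2}\Lambda^{-d}J^{d/2-5/2}.$$
We used Lemma \ref{int}, \eqref{small}, and the fact that $\Delta_{n_4}$ dominates because $\Lambda\to\infty$. Since $\Lambda^{10(d+k)}\le J$, this term dominates all the others and tends to infinity.
\end{proof}

\subsubsection{Result}

\begin{proof}[Proof of Theorem \ref{B}]
Put $a=|\alpha|^2$, $b=|\beta|^2$ and $\I=(a,b,\|z_1\|_0^2,\dots,\|z_4\|_0^2)$. The charges in $\K$ are $0$ and $\pm\mathbf r$, so
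$$\K=f_0(a,b)+\sum_i\langle B_i(a,b)z_i,z_i\rangle_{L^2}+V_{a,b}(z)+2\operatorname{Re}\big[\alpha^2\bar\beta^2W_{a,b}(z_1,\bar z_2,\bar z_3,z_4)\big].$$
Here $B_i$ is Hermitian, $V$ is quartic of charge zero, and $W$ is quadrilinear. For $a,b\le h$, these objects and their first two derivatives in $(a,b)$ are $O(h^{-4}J^{2\sigma})$ in $L^2$ norms, by Theorem \ref{NF}(a). This is $O(h^{-C_1})$ with $C_1=d+6$. Note that $A=2C_1+3$.

\emph{Choice of the data.} By \eqref{eig} and Lemma \ref{int}(i), the largest eigenvalue of $B_i(0,0)$ is simple, with eigenvector $\Phi_{n_i}$ and gap $\gtrsim hJ^{-3/2}\gg h^2$. So the largest eigenvalue $b_i$ of $B_i^0=B_i(h^A,h^A)$ is simple, with gap at least $h^2$. It has a unit eigenvector $e_i=\Phi_{n_i}+O(h^{A-C_1-2})$.

On the subspace $z_i=\zeta_ie_i$ we have
\begin{equation}\label{model}
\K=f(\I)+2\operatorname{Re}\big(\gamma(a,b)\,\zeta_1\m\big),\qquad \m=\alpha^2\bar\beta^2\bar\zeta_2\bar\zeta_3\zeta_4 .
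\end{equation}
The Hessian of $f$ is $O(h^{-C_1})$. Moreover $\gamma(h^A,h^A)=\gamma_0+O(h)$ has modulus at least $1$, by Lemma \ref{coupling}. Let $v^0$ be the point
$$\alpha=\beta=h^{A/2},\qquad\zeta_1=0,\qquad\zeta_2=\zeta_3=\delta,\qquad\zeta_4=h^{-3A}\delta,$$
and let $\I^0$ be its actions. By \eqref{freq},
$$\mathbf r\cdot\nabla f(\I^0)=2\nu+\Omega_*+O(hn_4^{-1/2}).$$
This is a continuous function of $I_0$, and it changes sign on the interval \eqref{window}. Choose $I_0$ so that
\begin{equation}\label{tuned}
\mathbf r\cdot\nabla f(\I^0)=0,
\end{equation}
and set $\psi_0=\tau_1\tau_2\big(\sqrt{I_0}\,\Phi_0+\tau_3(v^0)\big)$. The contribution of $z_4$ to the squared $\tH^s$ norm is $O(\epsilon^2h^{-6A}\Lambda^{-s})=o(\epsilon^2)$. With \eqref{tau3} we get $\|\psi_0\|_s^2\le(\frac14+\frac18+o(1))\epsilon^2\le\epsilon^2$.

Suppose that $\|\psi(t)\|_s$ does not reach $(5/4)^s\epsilon$ by time $\delta^{-2}$. Then the solution exists on $[0,\delta^{-2}]$ and Proposition \ref{red} applies. After the change of variables $\tau_3^{-1}$ we obtain a curve, still denoted by $v$, with
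\begin{equation}\label{ode}
v(0)=v^0,\qquad\|\dot v-X_\K(v)\|_0\preceq\delta^5 .
\end{equation}

\emph{The curve stays near the subspace.} The flow of $\K$ conserves $\K$ and the components of $\I$ orthogonal to $\mathbf r$. By \eqref{ode},
\begin{equation}\label{cons}
\K(v)-\K(v^0)\preceq\delta^3,\qquad\I-\I^0-\|z_1\|_0^2\,\mathbf r\preceq\delta^3 .
\end{equation}
Since $\|z_2\|_0^2\ge0$, we get $\|z_1\|_0^2\le2\delta^2$, hence $|\I-\I^0|=O(\delta^2)$. By \eqref{tuned} and \eqref{cons}, $f(\I)-f(\I^0)\preceq\delta^3$. On the other hand, the form of $\K$ gives
$$\K(v)-f(\I)+\sum_i\langle(b_i-B_i^0)z_i,z_i\rangle_{L^2}\preceq\delta^4 .$$
The last sum vanishes at $t=0$, so it remains $\preceq\delta^3$. Write $z_i=\zeta_ie_i+z_i^\perp$ with $z_i^\perp\perp e_i$. The spectral gap yields $\|z_i^\perp\|_0\preceq\delta^{3/2}$.

We have $\langle B_i^0z_i^\perp,e_i\rangle_{L^2}=0$ and $B_i(a,b)-B_i^0\preceq\delta^2$. It follows that $(\alpha,\beta,\zeta)$ solves the Hamilton equations of \eqref{model} with errors $\preceq\delta^{5/2}$ for $\alpha,\beta$, and $\preceq\delta^{7/2}$ for the $\zeta_i$.

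\emph{Transfer of energy.} Let $\varpi=|\gamma(h^A,h^A)|h^{-A}\delta^2$, so that $|\gamma\m|=\varpi\delta$ at $t=0$. As long as $|\zeta_1|\le\delta/2$, \eqref{cons} keeps the moduli of $\alpha,\beta,\zeta_2,\zeta_3,\zeta_4$ within a factor $2$ of their initial values. With $f_1=\partial f/\partial|\zeta_1|^2$, the equations become
$$i\dot\zeta_1=f_1\zeta_1+\overline{\gamma(h^A,h^A)}\,\bar\m+o(\varpi\delta),\qquad i\frac{d\bar\m}{dt}=(f_1+\mathsf e)\bar\m .$$
The error $\mathsf e$ has three parts. The detuning $\mathbf r\cdot\nabla f$ is $O(h^{-C_1}\delta^2)=o(\varpi)$. The terms of size $|\gamma\zeta_1\m|/|\zeta|^2$, where $\zeta$ is a factor of $\m$, are at most an absolute constant times $\varpi$. The remaining terms, including those with $\nabla\gamma$, are $\preceq\delta^{5/2}$, hence $o(\varpi)$. So $|\mathsf e|\le C_2\varpi$, with $C_2$ absolute.

Multiply both unknowns by $\exp(i\int_0^tf_1)$ and integrate. For a small absolute constant $c_0>0$ we obtain
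$$\tfrac12\varpi\delta t\le|\zeta_1(t)|\le2\varpi\delta t\qquad\text{for }t\le t_*:=c_0/\varpi .$$
In particular $|\zeta_1|<\delta/2$ on this interval. Also $t_*\le\delta^{-2}$.

By \eqref{tau3}, the component of $(\tau_1\tau_2)^{-1}\psi(t_*)$ in $E_{n_1}$ has $L^2$ norm at least $c_0\delta/3$. Since $4n_1+d\ge1.7(4n_3+d)$,
$$\|\psi(t_*)\|_s\ge\frac{c_0}{13}\,(1.7)^{s/2}\epsilon>(5/4)^s\epsilon$$
for large $s$. This is a contradiction. By \eqref{time}, the theorem holds with $C_0=28A+3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{int}]
(i) From $\sum_nL_n^{(a)}(t)X^n=(1-X)^{-a-1}e^{-tX/(1-X)}$ we get
$$\sum_{n,n'}X^nY^{n'}\int_0^\infty L_n^{(a)}L_{n'}^{(a)}t^ae^{-2t}dt=\Gamma(a+1)(2-X-Y)^{-a-1}.$$
Dividing the diagonal coefficients by $\int(L_n^{(a)})^2t^ae^{-t}dt=\Gamma(n+a+1)/n!$ gives
$$c_{n,l}=\frac{(2\pi)^{-d/2}\,\Gamma(2n+d/2)}{4^n\,(n-l)!\,\Gamma(n+l+d/2)}.$$
Both claims follow, the first by Stirling's formula.

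(ii) Let $F_n(x)=n^{-1/4}(|x|+n^{-1/2})^{-(d-1)/2}$. For $l\le1$, the uniform bounds on Laguerre functions \cite[Lemma 1.5.3]{Th} give
\begin{equation}\label{bounds}
|\Phi_{n,l}|\lesssim F_n\ \text{ for }|x|\le\sqrt n,\qquad\int_{|x|\ge1}\Phi_{n,l}^4\lesssim\frac{\log n}n .
\end{equation}
These imply the two upper bounds. Let $\mathsf s_n$ be the uniform probability measure on the sphere of radius $\sqrt{4n+d}$. We have $\Phi_n(0)\sim c\,n^{(d-2)/4}$, and so $|\Phi_n(0)\hat{\mathsf s}_n|\lesssim F_n$. Hilb's formula \cite[Theorem 8.22.4]{Sz} states that, on bounded sets,
\begin{equation}\label{hilb}
\Phi_n=\Phi_n(0)\,\hat{\mathsf s}_n+O(n^{-1/2}F_n).
\end{equation}
By \eqref{bounds}, \eqref{hilb}, the asymptotics of Bessel functions and the Riemann--Lebesgue lemma, $\sqrt n\,\Delta_n$ tends to a positive multiple of $\int(\Phi_{1,0}^2-\Phi_{1,1}^2)|x|^{1-d}dx$. With $t=|x|^2$, this is a positive multiple of
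$$\int_0^\infty\Big(\frac d2-2t+\frac{2t^2}{d+2}\Big)t^{-1/2}e^{-t}dt=\sqrt\pi\,\frac{d^2-1}{2(d+2)}>0 .$$

(iii) Let first $d\ge3$. Then $\|F_n\|_{L^4}^4\lesssim n^{d/2-2}$ and $\int_{|x|\ge1}F_n^4\lesssim1/n$. Using \eqref{hilb} for $|x|\le1$ and \eqref{bounds} for $|x|\ge1$, we get
$$\Gamma=\prod_i\Phi_{n_i}(0)\int_{\R^d}\prod_i\hat{\mathsf s}_{n_i}\,dx+O(\Lambda J^{d/2-5/2}\log J).$$
By Plancherel's theorem, the integral is $(2\pi)^d$ times the integral of the density of $\mathsf s_{n_2}*\mathsf s_{n_3}$ against the probability measure $\mathsf s_{n_1}*\mathsf s_{n_4}$. A point in the support of the latter has squared length $(4+o(1))(n_2+n_3)$. It is thus the sum of two nearly orthogonal vectors on the spheres carrying $\mathsf s_{n_2}$ and $\mathsf s_{n_3}$. At such a point the density is $\asymp J^{-d/2}$, by scaling. Since $\prod\Phi_{n_i}(0)\asymp J^{d-2}\Lambda^{-(d-2)/4}$, the claim follows.

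For $d=2$ we compute exactly, with a classical generating function (compare \cite{AIK}). Put $U=X_1+X_4$, $P=X_1X_4$, $U'=X_2+X_3$ and $P'=X_2X_3$. Then
$$\sum_{n_1,\dots,n_4}\prod_iX_i^{n_i}\int\prod_i\Phi_{n_i}=\frac1\pi\big[2(1-PP')-(U-PU')-(U'-P'U)\big]^{-1}.$$
To select the terms with $n_1+n_4=n_2+n_3$, multiply $X_1,X_4$ by $e^{i\phi}$ and $X_2,X_3$ by $e^{-i\phi}$, and average over $\phi$. The result is
$$\frac1{2\pi}\big[(1-PP')^2-(U-PU')(U'-P'U)\big]^{-1/2}=\frac1{2\pi}\prod_{\substack{i\in\{1,4\}\\ i'\in\{2,3\}}}(1-X_iX_{i'})^{-1/2}.$$
Write $(1-X)^{-1/2}=\sum g_iX^i$. The $g_i$ are positive and decreasing, $g_i\asymp(1+i)^{-1/2}$, and $\sum_{i\le n}g_ig_{n-i}=1$. Hence
$$\Gamma=\frac1{2\pi}\sum_{i=0}^{n_4}g_i\,g_{n_4-i}\,g_{n_2-i}\,g_{n_3-n_4+i}\ge\frac{g_{n_2}g_{n_3}}{2\pi}\gtrsim J^{-1}.\qedhere$$
\end{proof}

\begin{thebibliography}{CKSTT}
\bibitem[AK]{AK} C. Abou Khalil, \emph{Birkhoff normal form in low regularity for the nonlinear quantum harmonic oscillator}, arXiv:2211.13076.
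\bibitem[AIK]{AIK} R. Askey, M. Ismail, T. Koornwinder, \emph{Weighted permutation problems and Laguerre polynomials}, J. Combin. Theory Ser. A 25 (1978).
\bibitem[BBGI]{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert, R. Imekraz, \emph{Almost global existence for Hamiltonian PDEs on compact manifolds}, arXiv:2502.17969.
\bibitem[BFM]{BFM} D. Bambusi, R. Feola, R. Montalto, \emph{Almost global existence for some Hamiltonian PDEs with small Cauchy data on general tori}, Comm. Math. Phys. 405 (2024).
\bibitem[BG]{BG06} D. Bambusi, B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006).
\bibitem[BGL]{BGL} D. Bambusi, M. Guardia, B. Langella, \emph{Growth of Sobolev norm for NLS with a multiplicative potential}, arXiv:2612.26677.
\bibitem[BeG1]{BeG1} J. Bernier, B. Gr\'ebert, \emph{Birkhoff normal forms for Hamiltonian PDEs in their energy space}, J. \'Ec. polytech. Math. 9 (2022).
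\bibitem[BeG2]{BeG2} J. Bernier, B. Gr\'ebert, \emph{Almost global existence for some nonlinear Schr\"odinger equations on $\mathbb T^d$ in low regularity}, arXiv:2203.05799.
\bibitem[BMP]{BMP} L. Biasco, J. E. Massetti, M. Procesi, \emph{An abstract Birkhoff normal form theorem and exponential type stability of the 1d NLS}, Comm. Math. Phys. 375 (2020).
\bibitem[Bo99]{Bo99} J. Bourgain, \emph{On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential}, J. Anal. Math. 77 (1999).
\bibitem[Bo00]{Bo00} J. Bourgain, \emph{On diffusion in high-dimensional Hamiltonian systems and PDE}, J. Anal. Math. 80 (2000).
\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
\bibitem[DG]{DG} J. Dziuba\'nski, P. G{\l}owacki, \emph{Sobolev spaces related to Schr\"odinger operators with polynomial potentials}, Math. Z. 262 (2009).
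\bibitem[Giu]{Giu} F. Giuliani, \emph{Sobolev instability in the cubic NLS equation with convolution potentials on irrational tori}, arXiv:2308.13468.
\bibitem[GIP]{GIP} B. Gr\'ebert, R. Imekraz, \'E. Paturel, \emph{Normal forms for semilinear quantum harmonic oscillators}, Comm. Math. Phys. 291 (2009); arXiv:0808.0995.
\bibitem[Gu]{Gu} M. Guardia, \emph{Growth of Sobolev norms in the cubic nonlinear Schr\"odinger equation with a convolution potential}, Comm. Math. Phys. 329 (2014).
\bibitem[HW]{HW} M. B. Hastings, X.-G. Wen, \emph{Quasiadiabatic continuation of quantum states}, Phys. Rev. B 72 (2005).
\bibitem[LX]{LX} J. Liu, D. Xiang, \emph{A Birkhoff normal form theorem for partial differential equations on torus}, arXiv:2411.13312.
\bibitem[SLD]{SLD} M. Sun, X. Li, Y. Dong, \emph{Long-time stability of nonlinear Klein--Gordon equations on compact manifolds with boundary}, arXiv:2612.50376.
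\bibitem[Sz]{Sz} G. Szeg\H{o}, \emph{Orthogonal polynomials}, 4th ed., Amer. Math. Soc., 1975.
\bibitem[Th]{Th} S. Thangavelu, \emph{Lectures on Hermite and Laguerre expansions}, Princeton Univ. Press, 1993.
\end{thebibliography}

\end{document}
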